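\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Dynamic Asymptotic Dimension: the optimal bound on nuclear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
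\maketitle

\begin{abstract}
Guentner, Willett, and Yu bounded the nuclear dimension of the $C^*$-algebra of a free \'etale groupoid by $(N+1)(d+1)-1$, where $d$ is the dynamic asymptotic dimension and $N$ is the covering dimension of the unit space. We replace this bound by $\max\{N,1\}$ whenever $d$ is finite. The new bound is attained for every $N$ and every $d\geq1$. It allows twists, and needs no countability, minimality, or Jiang--Su stability assumption.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to find the best bound on nuclear dimension that can be obtained from dynamic asymptotic dimension. All groupoids are locally compact, Hausdorff, and \'etale. A groupoid is \emph{free}, or principal, if its isotropy groups are trivial. A locally compact space has dimension at most $N$ if its compact subsets have covering dimension at most $N$.

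We recall the notion introduced in \cite[Definition 5.1]{GWY}.

\begin{definition}
A groupoid $G$ has \emph{dynamic asymptotic dimension} at most $d$ if, given an open relatively compact $K\subseteq G$, one can cover $s(K)\cup r(K)$ by open sets $U_0,\dots,U_d$ so that, for each $i$, the arrows of $K$ with both endpoints in $U_i$ generate a relatively compact subgroupoid.
\end{definition}

Suppose that $G$ is free, has dynamic asymptotic dimension $d$, and has unit space of dimension $N$. Under a technical hypothesis that follows from second countability, Guentner, Willett, and Yu \cite[Theorem 8.6]{GWY} proved that
$$
\dn C^*_r(G)\leq (N+1)(d+1)-1,
$$
where $\dn$ is the nuclear dimension of Winter and Zacharias \cite{WZ}. Our main result shows that the value of $d$ is irrelevant.

\begin{theorem}\label{main}
Let $G$ be a free \'etale groupoid with finite dynamic asymptotic dimension, whose unit space has dimension at most $N$. Then for every twist $\Sigma$ over $G$,
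$$
\dn C^*_r(G,\Sigma)\leq\max\{N,1\}.
$$
\end{theorem}

\subsection*{Implications}

The following consequences are proved at the end of Section \ref{ndsec}.

\begin{theorem}\label{imp}
\begin{enumerate}
\item[(i)] For all $N\geq0$ and $d\geq1$, equality holds in Theorem \ref{main} for some free groupoid with dynamic asymptotic dimension $d$ and unit space of dimension $N$.
\item[(ii)] Let $G$ be as in Theorem \ref{main} and second countable. If $N\leq1$, then the nuclear dimension is zero if the algebra is AF, and one otherwise. If $N\geq 1$ and the units with discrete orbit form a set of dimension $N$, then the nuclear dimension is $N$.
\item[(iii)] If a finitely generated virtually nilpotent group $\Gamma$ acts freely on a compact metrizable space $X$, then $\dn(C(X)\rtimes\Gamma)\leq\max\{\dim X,1\}$.
\end{enumerate}
\end{theorem}

\subsection*{Earlier work and methods}

The product bound was extended to twists in \cite{CDGHV} and to non-free groupoids in \cite{BoLi}. We know of no better general bound, but the bound one is known in three important situations. Simple algebras of finite nuclear dimension have nuclear dimension at most one \cite{CETWW}. A recent preprint \cite{OAI} extends this to separable algebras with no elementary ideal subquotients. Guo, Li, Zhang, and Zhu \cite{GLZZ} obtain the bound one for uniform Roe algebras of spaces with property A; here the unit space is zero-dimensional. Theorem \ref{main} allows elementary subquotients in families of any finite dimension. Such families are a known difficulty: in the work of Evington, Faurot, and Schafhauser on extensions \cite{EFS}, an ideal $C(\mathbb T)\otimes\mathcal K$ costs one extra colour.

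In outline, we cut the unit space along a small set, so that what remains lies in one compact subgroupoid and can be treated with $N+1$ colours. We then add the cut to colour zero. It is absorbed there, provided that colour zero takes a dense enough set of values on sets much larger than the cut. To prescribe these values we have to split finite pieces of orbits into almost reducing subspaces, and this step uses the universal coefficient theorem (UCT).

Several ingredients have precedents. Reusing a colour by absorption goes back to Brake and Winter \cite{BW}, and is also the method of \cite{EFS}. Matching a cut with distant points of the same local type, and the relevance of Haxell's theorem to this, appear in \cite{GLZZ}. Lemma \ref{marker} is a marker lemma in the tradition of \cite{Sz}. Lemma \ref{qd} adapts Schafhauser's proof \cite{Sch} of the Tikuisis--White--Winter theorem. Lemma \ref{transfer} is modelled on the transfer of comparison to central sequences in \cite{RT}.

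\subsection*{Outline of the paper}

Section \ref{towsec} sets up towers. Section \ref{cutsec} constructs the cut, and Section \ref{splitsec} proves the splitting result; these two sections are independent of each other. Section \ref{pousec} combines them to build partitions of unity with prescribed values. Section \ref{ndsec} contains the absorption argument and the proofs of the theorems above.

\section{Bounded sets and towers}\label{towsec}

In this section we fix notation and describe compact subgroupoids locally.

Until the last step of the proof of Theorem \ref{main}, $G$ is free and second countable, with dynamic asymptotic dimension $d<\infty$. Its unit space $X$ is compact, carries a fixed metric, and has dimension at most $N$, where $N\geq1$. We put
$$
A=C^*_r(G,\Sigma),\qquad m=(d+1)(N+1).
$$
By \cite[Section 8]{GWY}, $G$ is amenable, so $A$ is nuclear. We write $C_c(G)$ for the compactly supported sections of the line bundle of $\Sigma$, and only use bisections over which this bundle is trivial. Regular representations are regarded as acting on the $\ell^2$-spaces of orbits. We abbreviate `completely positive and contractive' to c.p.c., and fix a free ultrafilter $\omega$ on $\N$. For the classical dimension theory that we use, see \cite{Eng}.

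\begin{definition}
A \emph{scale} is a compact set $K=K^{-1}\subseteq G$ containing $X$. For $Y\subseteq X$, put $KY=r(K\cap s^{-1}(Y))$. The \emph{$K$-components} of $Y$ are the components of the graph on $Y$ whose edges are arrows of $K$. The set $Y$ is \emph{$K$-bounded} if these have uniformly bounded cardinality. A function $f$ is \emph{$(K,\delta)$-invariant} if $|f(r(\gamma))-f(s(\gamma))|\leq\delta$ for $\gamma\in K$.
\end{definition}

The sets $Kx$ have uniformly bounded cardinality. If $f$ is $(K,\delta)$-invariant and $a$ is supported in $K$, then $\|[f,a]\|$ is at most $\delta\|a\|$ times a constant depending on $K$. Compact subgroupoids are always assumed to contain $X$. As $G$ is free, a scale $K$ generates a compact subgroupoid exactly when $X$ is $K$-bounded.

\begin{lemma}\label{basic}
Let $K$ be a scale, $\delta>0$, and $H$ a compact subgroupoid.
\begin{enumerate}
\item[(i)] There are continuous $(K,\delta)$-invariant functions $f_0,\dots,f_d:X\to[0,1]$ with $K$-bounded supports and $\max_if_i=1$.
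\item[(ii)] There is $n=n(\delta)$ such that, for compact $W$ and open $W'\supseteq K^nW$, some continuous $(K,\delta)$-invariant function $X\to[0,1]$ is one on $W$ and supported in $W'$.
\item[(iii)] There are subgroupoids $H\subseteq H_0\subseteq H_1$ with $H_0$ open and $H_1$ compact.
\item[(iv)] If $Y$ is compact and $KHK$-bounded, then some compact subgroupoid contains $H$ and all arrows of $K$ with an endpoint in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $f_i=\min\{1,(d+1)\phi_i^2\}$, with $\phi_i$ from \cite[Proposition 7.1]{GWY} for a small enough tolerance. For (ii), choose open sets $W_0,\dots,W_n$ with $W\subseteq W_0$, $K\overline{W_{j-1}}\subseteq W_j$, and $\overline{W_n}\subseteq W'$. The average of Urysohn functions for the pairs $\overline{W_{j-1}}\subseteq W_j$ is $(K,2/n)$-invariant.

For (iii), suppose that $H$-orbits have at most $n$ points. The same holds for the groupoid generated by a small enough compact symmetric neighbourhood $L$ of $H$. Otherwise, for each such $L$ there are $n+1$ distinct arrows in $L^n$ with a common source. Letting $L$ shrink and passing to a limit gives $n+1$ such arrows in $H$; they remain distinct because $X$ is open in $G$. Now let $L$ generate $H_1$, and let its interior generate $H_0$.

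For (iv), consider a word in $H$ and the given arrows. Consecutive visits to $Y$ are joined by arrows of $KHK$. So the word lies in $HKH'KH$, where $H'$ is the compact subgroupoid generated by the restriction of $KHK$ to $Y$.
\end{proof}

Given $H\subseteq H_0\subseteq H_1$ as above, let $q:X\to Z=X/H_1$ be the quotient map, and let $E=C^*_r(H_0,\Sigma)\subseteq A$. We regard points of $Z$ as finite subsets of $X$. Then $E$ is a unital $C(Z)$-algebra with fibres
$$
E_z=\bigoplus_\Omega\mathcal B(\ell^2\Omega),
$$
where $\Omega$ runs over the $H_0$-orbits in $z$.

\begin{lemma}\label{charts}
The space $Z$ is compact and metrizable, of dimension at most $N$. There is $\delta_0>0$ such that distinct points of any $z\in Z$ are more than $\delta_0$ apart. Given $\epsilon>0$ and a finite set $\mathcal G\subseteq E$, each $z\in Z$ has an open neighbourhood $U$ with the following properties.
\begin{enumerate}
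\item[(i)] The set $q^{-1}(U)$ is a disjoint union of open sets $V_x$, $x\in z$, with $V_x$ inside the ball of radius $\min\{\epsilon,\delta_0/4\}$ about $x$.
\item[(ii)] For each $H_0$-orbit $\Omega\subseteq z$, the set $\bigcup_{x\in\Omega}V_x$ is $H$-invariant, and bisections in $H_0$ carry these $V_x$ onto each other. Unit sections $e_{xx'}$ over these bisections form matrix units with $e_{xx}=1_{V_x}$, and so define a unital $*$-homomorphism $\pi_z:E_z\to M(C_0(U)E)$.
\item[(iii)] For $y\in\mathcal G$, the element $y-\pi_z(y_z)$ has norm at most $\epsilon$ over $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equivalence relation given by $H_1$ is closed, so $Z$ is compact metrizable and $q$ is closed. The number $\delta_0$ exists because $r$ and $s$ never agree on the compact set $H_1\setminus X$. Hence $Z$ is a finite union of homeomorphic images of small closed subsets of $X$, and $\dim Z\leq N$ by the sum theorem.

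Part (i) holds for small $U$ since $q$ is closed. For (ii), fix $x_0\in\Omega$. Choose bisections in $H_0$ through the arrows from $x_0$ to the points $x\in\Omega$, and unit sections $e_{xx_0}$ over them. Put $e_{xx'}=e_{xx_0}e_{x'x_0}^*$. These bisections preserve $q$, so they match up the sets $V_x$ when $U$ is small. By compactness they also contain all arrows of $H$ over a small $U$. Part (iii) is upper semicontinuity of the fibre norm.
\end{proof}

We call $U$, or any open subset of it, a \emph{chart} with \emph{centre} $z$. The sets $V_x$ over a chart are its \emph{levels}, and the sets $\bigcup_{x\in\Omega}V_x$ are its \emph{towers}.

\begin{construction}\label{system}
Fix a scale $K$ and $\delta>0$. Lemma \ref{basic}(i) for $K^2$, followed by (iv), gives functions $f_i$ and compact subgroupoids $H^i$ containing all arrows of $K$ with an endpoint in $\supp f_i$. Form the corresponding $Z^i$ and $E^i$. Cover $Z^i$ by finitely many charts $U_\beta$, as small as we please, with centres $z_\beta$, falling into $N+1$ families of disjoint sets. Choose $g_\beta\in C_c(U_\beta)$ with values in $[0,1]$ so that the sets $\{g_\beta=1\}$ cover $Z^i$.

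As $i$ varies we get $m$ families $\nu$, each consisting of disjoint towers. Put $g_\nu=\sum_{\beta\in\nu}g_\beta$ and $\chi_\nu=f_ig_\nu$, where $i$ is the index belonging to $\nu$. Then $\max_\nu\chi_\nu=1$. If $a$ is supported in $K$, then $af_i\in E^i$, so $[\chi_\nu,a]=g_\nu[f_i,a]$. For finitely many such $a$ and small enough charts, we have to any given accuracy
\begin{equation}\label{factor}
\chi_\nu^{1/2}a\chi_\nu^{1/2}\approx\sum_{\beta\in\nu}g_\beta\,\pi_{z_\beta}\big((f_i^{1/2}af_i^{1/2})_{z_\beta}\big).
\end{equation}
The right side is a c.p.c.\ map from $A$ to $\bigoplus_\beta E^i_{z_\beta}$, given by compressing regular representations, followed by a c.p.c.\ order zero map.
\end{construction}

\section{Small cuts}\label{cutsec}

Our goal in this section is Proposition \ref{cut}. It provides a cut that is dominated by a set of markers, each of which is surrounded by many uncut points of the same type.

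For open $O\subseteq X$, let $[O]$ be the Cuntz class in $A$ of a non-negative function that is non-zero exactly on $O$. This is subadditive, additive on disjoint sets, and preserved by bisections. For arbitrary $P\subseteq X$, an inequality $l[P]\leq m[O]$ means that it holds for some open set containing $P$. Comparing ranks in a regular representation, it implies $l|P\cap Gx|\leq m|O\cap Gx|$ for all $x$.

\begin{lemma}\label{smallcut}
Fix a scale $K$, $\delta>0$, $l\in\N$, and finitely many pairs $(P,O)$ with $P$ compact, $O$ open, and $P\subseteq GO$. There is a continuous $(K,\delta)$-invariant $\mu:X\to[0,1]$ such that $\overline{\{\mu<1\}}$ is $K$-bounded and $l[P\cap\supp\mu]\leq m[O]$ for every pair.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(ii) it suffices to find, for an arbitrary scale $K$, an open set $W$ such that $X\setminus W$ is $K$-bounded and $l[P\cap K\overline W]\leq m[O]$.

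We may assume $P\subseteq O$. Indeed, $P$ is a union of some number $C$ of compact sets, each carried into $O$ by a bisection inside a scale $L$. Replace $P$ by the union of their images, $l$ by $Cl$, and $K$ by a scale containing $LK$.

Let $M$ exceed $l$ times the number of pairs, and put $\eta=1/(10M)$. Apply Construction \ref{system} to $(K,\eta)$. Take the charts so small that $|f_i-f_i(x)|<\eta$ on each level $V_x$, and that a level meeting $P$ lies in $O$.

Let $T$ be a tower over $U_\beta\subseteq Z^i$. Say that its level $V_x$ is in group $j$ if $(j-1)/M<f_i(x)\leq j/M$. For each pair, fewer than $l$ groups contain more than a fraction $1/l$ of the levels of $T$ that meet $P$. Choose $j\in\{1,\dots,M\}$ that is not exceptional in this sense for any pair, and put
$$
W_T=\big\{x\in T: g_\beta(x)>\tfrac12,\ |f_i(x)-(j-\tfrac12)/M|<\eta\big\}.
$$
Then $K\overline{W_T}$ lies in the levels of group $j$. All levels of $T$ have the same class, so $l[P\cap K\overline{W_T}]\leq[O\cap T]$. Summing over the $m$ families gives the required inequality for $W=\bigcup_TW_T$.

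Given $x\notin W$, choose $i$ and a tower $T\ni x$ over $U_\beta\subseteq Z^i$ with $f_i(x)=g_\beta(x)=1$. A $K$-path from $x$ stays in the $H^i$-orbit of $x$ as long as $f_i>0$, and $f_i$ changes by at most $\eta$ at each step. So the path cannot leave this orbit without entering $W_T$. Hence $X\setminus W$ is $K$-bounded.
\end{proof}

\begin{lemma}\label{marker}
Let $K$ be a scale, and let $P\subseteq O$ with $P$ compact and $O$ open. There is an open set $Y$ with $\overline Y\subseteq O$ and $P\subseteq GY$, such that the $K$-components of $\overline Y$ have at most $N+1$ points.
\end{lemma}

\begin{proof}
Let $T$ be the compact space of tuples $(\gamma_0,\dots,\gamma_{N+1})$ of distinct arrows in $K^{N+1}$ with a common source. It is a finite union of compact sets $T'$ of dimension at most $N$, on each of which the maps $r(\gamma_j)$ are injective and have disjoint images. For $\xi\in C(X,\R)$, consider the map
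$$
\big(\xi(r(\gamma_j))-\xi(r(\gamma_0))\big)_{j=1}^{N+1}:T'\to\R^{N+1}.
$$
An arbitrarily small perturbation of this map omits zero, and by Tietze's theorem it comes from a small perturbation of $\xi$. So an open dense set of functions $\xi$ are non-constant on the ranges of every tuple in $T$. Choose one with $\xi>1$ on $P$ and $\xi<1$ off $O$. By compactness there is $\eta>0$ such that $\xi$ oscillates by more than $(N+1)\eta$ on each tuple.

Let $K'$ be a compact neighbourhood of $K$, and put
$$
Y=\{x:\xi(x)>1\text{ and }\xi(x')<\xi(x)+\eta\text{ for all }x'\in K'x\}.
$$
This is open, and $\overline Y\subseteq O$. On an orbit meeting $P$, any point where $\xi$ is close enough to its supremum lies in $Y$. By continuity, $\xi$ differs by at most $\eta$ at $K$-adjacent points of $\overline Y$. So a connected set of $N+2$ points in $\overline Y$ would contradict the choice of $\eta$.
\end{proof}

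\begin{proposition}\label{cut}
Fix a scale $K$, $\delta>0$, $l,\kappa\in\N$, and finitely many pairs $P_\alpha\subseteq O_\alpha$ with $P_\alpha$ compact and $O_\alpha$ open. There are a continuous $(K,\delta)$-invariant $\mu:X\to[0,1]$, a compact subgroupoid $H$, and open sets $Y_\alpha$ such that:
\begin{enumerate}
\item[(i)] $H$ contains every arrow of $K$ with an endpoint in $\{\mu<1\}$;
\item[(ii)] $l[P_\alpha\cap\{\mu>0\}]\leq m[Y_\alpha]$;
\item[(iii)] $|\Omega\cap O_\alpha\cap\{\mu=0\}|\geq\kappa|\Omega\cap\overline{Y_\alpha}|$ for every finite $H$-invariant set $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\kappa'=(N+1)\kappa$. Let $\mu_1$ be given by Lemma \ref{smallcut} for $K^2$, $\delta/3$, the integer $m\kappa'$, and the given pairs. Every orbit meeting $P'_\alpha=P_\alpha\cap\supp\mu_1$ has at least $\kappa'$ points in $O_\alpha$. By compactness there are a scale $L$ and open sets $O'_\alpha\supseteq P'_\alpha$ with
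$$
|Lx\cap O_\alpha|\geq\kappa'\qquad(x\in O'_\alpha).
$$
Let $n=n(\delta/3)$ be as in Lemma \ref{basic}(ii), and let $L'$ be a scale containing $K^{n+1}L$.

Starting with $H=X$, we enlarge $H$ finitely many times using Lemma \ref{basic}(iv).
\begin{itemize}
\item Adjoin the arrows of $K$ with an endpoint in $\overline{\{\mu_1<1\}}$.
\item For each $\alpha$ in turn, choose $Y_\alpha$ by Lemma \ref{marker} for $P'_\alpha\subseteq O'_\alpha$ and the current scale $L'HL'$. Adjoin the arrows of $L'$ with an endpoint in $\overline{Y_\alpha}$.
\item Choose $\mu_2$ by Lemma \ref{smallcut} for $KHK$, $\delta/3$, $l$, and the pairs $(P'_\alpha,Y_\alpha)$. Adjoin the arrows of $K$ with an endpoint in $\overline{\{\mu_2<1\}}$.
\end{itemize}
Take $H\subseteq H_0\subseteq H_1$ as in Lemma \ref{basic}(iii). The set of points at which all arrows of $K$ lie in $H_0$ is open and contains each $K^nL\overline{Y_\alpha}$. So it supports a continuous $(K,\delta/3)$-invariant function $\mu_3:X\to[0,1]$ that is one on each $L\overline{Y_\alpha}$. Put $\mu=\mu_1\mu_2(1-\mu_3)$, and replace $H$ by $H_1$.

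Parts (i) and (ii) hold by construction. For (iii), each $x\in\Omega\cap\overline{Y_\alpha}$ contributes at least $\kappa'$ points of $Lx\cap O_\alpha$ to the set on the left. A point is contributed at most $N+1$ times, since its contributors are mutually $L^2$-adjacent in $\overline{Y_\alpha}$.
\end{proof}

\section{Splitting finite pieces of orbits}\label{splitsec}

In this section we show that a finite piece of an orbit, softened at its boundary, has many almost reducing subspaces of bounded size. Operators act on the $\ell^2$-space of the orbit in question.

\begin{proposition}\label{split}
For finite $\F\subseteq C_c(G)$ and $\epsilon>0$, there are $\kappa_0\in\N$, a scale $K$, and $\delta>0$ with the following property. Let $b$ be a $(K,\delta)$-invariant function from an orbit to $[0,1]$ with finite support $\Omega$. Let $k\geq1$, and let $Q\subseteq\{b=1\}$ have at least $\kappa_0k$ points. Then there are $k$ triples $(S,p,x)$, with pairwise disjoint sets $S\subseteq\Omega$, such that:
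\begin{enumerate}
\item[(i)] $|S|\leq\kappa_0$, $x\in S\cap Q$, and $p$ is a projection on $\ell^2S$ with $p\delta_x=\delta_x$;
\item[(ii)] for $a\in\F$, the commutator $[p,b^{1/2}ab^{1/2}]$ is supported in $S\times S$ and has norm at most $\epsilon$.
\end{enumerate}
\end{proposition}

We call such triples \emph{atoms}. Suppose for the rest of this section that the proposition fails. Choose counterexamples $(b_n,\Omega_n,k_n,Q_n)$ for $\kappa_0=n$, $\delta=1/n$, and scales $K_n$ that eventually contain every compact set. Call a sequence of integers \emph{large} if its ratio to $k_n$ tends to infinity along $\omega$.

Let $B=\prod_\omega\mathcal B(\ell^2\Omega_n)$, and let $e\in B$ be represented by projections of rank $k_n$. The closed ideal $J$ generated by $e$ is the closure of the set of elements with representatives of rank $O(k_n)$. As $b_n$ asymptotically commutes with $A$, there is a $*$-homomorphism
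$$
\theta:C=C_0(0,1]\otimes A\to B,\qquad f\otimes a\mapsto\big(f(b_n)a|_{\ell^2\Omega_n}\big)_n.
$$
Put $I=\theta^{-1}(J)$. The algebra $C$ comes from a twist over the free amenable groupoid $(0,1]\times G$. Hence $C/I$ is the reduced algebra of the restriction to a closed invariant set $\Lambda\subseteq(0,1]\times X$ \cite[Corollary 4.9]{Ren}. It is separable and nuclear with a Cartan subalgebra, so it satisfies the UCT \cite{BaLi}.

Applying $\theta$ to functions on $(0,1]\times X$ shows that $\lambda\in\Lambda$ if and only if every neighbourhood of $\lambda$ contains $(b_n(x),x)$ for a large number of $x\in\Omega_n$. Since $|Q_n|$ is large and $X$ is compact, there is $x_0\in X$ each of whose neighbourhoods contains a large number of points of $Q_n$. So $\lambda_0=(1,x_0)$ is in $\Lambda$.

Extend $\lambda_0$ to a dense sequence $(\lambda_i)$ in $\Lambda$ in which each term recurs infinitely often. Let $\rho$ be the sum of the regular representations at the $\lambda_i$. It acts on $\ell^2\Gamma$, where $\Gamma$ is the disjoint union of their orbits. It is faithful on $C/I$, and its image contains no non-zero compact operator. Let $\gamma_0\in\Gamma$ be the point $\lambda_0$ in the first orbit.

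\begin{lemma}\label{copies}
Fix a finite set $S\subseteq\Gamma$ containing $\gamma_0$, finitely many tensors $f\otimes a$ with $a\in C_c(G)$, a scale $L$, $\eta>0$, and $M\in\N$. For $\omega$-almost all $n$ there are $Mk_n$ injections $\iota_t:S\to\Omega_n$, with $\iota_t(\gamma_0)\in Q_n$ and the sets $L\iota_t(S)$ pairwise disjoint, such that
$$
\big\|V_t^*f(b_n)aV_t-1_S\,\rho(f\otimes a)1_S\big\|<\eta .
$$
Here $V_t:\ell^2S\to\ell^2\Omega_n$ is an isometry taking each $\delta_\gamma$ to a multiple of $\delta_{\iota_t(\gamma)}$.
\end{lemma}

\begin{proof}
Enlarge $L$ to contain the supports of the elements $a$. Consider the part of $S$ in the orbit of $\lambda_i=(t_i,x_i)$, and choose bisections through the arrows from $x_i$ to its points. Suppose that $(b_n(x),x)$ is close enough to $\lambda_i$ and that $n$ is sufficiently big. Applying the bisections to $x$ gives a copy of this part in $\Omega_n$. On it $b_n$ is close to $t_i$, and the matrix of each $a$ is close to the original one, after the phases are matched using local trivializations.

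There is a large number of such $x$, and for $i=0$ we can take them in $Q_n$. We have to place $O(k_n)$ copies of parts of $S$ with disjoint $L$-neighbourhoods. Each copy placed excludes a bounded number of candidates, so we can place them one at a time.
\end{proof}

\begin{lemma}\label{qd}
The algebra $C/I$ is quasidiagonal.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the universal UHF algebra, and regard $B$ as a subalgebra of
$$
B'=\prod\nolimits_\omega\big(\mathcal B(\ell^2\Omega_n)\otimes\mathcal Q\big).
$$
Both $B'$ and $eB'e$ are isomorphic to $\mathcal Q_\omega$. This algebra has cancellation of projections, divisible $K_0$, and trivial $K_1$.

Any finite subset of $J$ is approximately fixed by a projection of $B$ whose rank is a constant multiple of $k_n$. This projection can be chosen to dominate a given projection in $J$. By separability and induction, we find orthogonal projections $e_1,e_2,\dots$ in $B$, each equivalent to $e$, such that the hereditary subalgebra $\I\cong\mathcal K\otimes\mathcal Q_\omega$ of $B'$ that they generate contains $\theta(I)$ and is invariant under multiplication by $\theta(C)$. Thus $\theta$ induces a map $\theta_0:C\to M(\I)$ and a Busby map $\zeta:C/I\to M(\I)/\I$.

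The corresponding extension algebra maps to $B'$ by $(\theta_0(c)+y,c+I)\mapsto\theta(c)+y$ for $y\in\I$. By cancellation, $K_0(\I)\to K_0(B')$ is injective. Hence the index map $K_1(C/I)\to K_0(\I)$ vanishes. Since $K_0(\I)$ is divisible and $K_1(\I)=0$, the UCT \cite{RS} gives
$$
[\zeta]=0\quad\text{in }\operatorname{Ext}(C/I,\I)=KK^1(C/I,\I).
$$

We next find a copy of $\rho$ orthogonal to $\I$. For $L$ containing the relevant supports, Lemma \ref{copies} gives isometries $\ell^2S\otimes\C^{Mk_n}\to\ell^2\Omega_n$ that compress $\theta$ approximately to $1_S\rho1_S\otimes1$. If $M>j|S|$, then by counting dimensions there is a $k_n$-dimensional subspace $W\subseteq\C^{Mk_n}$ such that the image of $\ell^2S\otimes W$ is orthogonal to $e_1,\dots,e_j$. A diagonal argument now gives $v_\gamma\in B$, for $\gamma\in\Gamma$, with
$$
v_\gamma^*v_{\gamma'}=\delta_{\gamma\gamma'}e,\qquad e_jv_\gamma=0,\qquad v_\gamma^*\theta(c)v_{\gamma'}=\rho(c)_{\gamma\gamma'}e .
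$$
Applying the last identity to $c^*c$ as well shows that $\theta(c)v_{\gamma'}=\sum_\gamma\rho(c)_{\gamma\gamma'}v_\gamma$.

Let $\I'\cong M_3(\I)$ be the hereditary subalgebra of $M_2(B')$ generated by all $e_j\oplus0$, $v_\gamma v_\gamma^*\oplus0$, and $0\oplus e_j$. Then $\theta\oplus0$ multiplies $\I'$ as $\theta_0\oplus(\rho\otimes1)\oplus0$. As $C/I$ is separable and nuclear and $\I$ is $\sigma$-unital, Kasparov's theorem \cite{Kas}, \cite[Section 15.12]{Bla} says that the trivial extension given by $(\rho\otimes1)\oplus0$ is absorbing. Its sum with $\zeta$ therefore splits. That is, there are $y(c)\in\I'$ such that the multipliers of $\I'$ given by
$$
\sigma(c)=(\theta(c)\oplus0)+y(c)\in M_2(B')
$$
define a $*$-homomorphism that vanishes on $I$.

The failure of $\sigma$ to be a $*$-homomorphism lies in $\I'$ and annihilates $\I'$, so it is zero. For the same reason $\sigma(I)=0$. The summand $\rho\otimes1$ shows that the kernel is exactly $I$. So the nuclear algebra $C/I$ embeds in $\mathcal Q_\omega$, and is quasidiagonal by the Choi--Effros lifting theorem.
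\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
We may assume $\F=\F^*$. A faithful representation of a separable quasidiagonal algebra that contains no non-zero compact operator is a quasidiagonal set of operators \cite[Theorem 7.2.5]{BO}. So there is a finite rank projection $p$ on $\ell^2\Gamma$ that almost fixes $\delta_{\gamma_0}$ and almost commutes with $\rho(\mathrm{id}\otimes a)$ for $a\in\F$. After a small perturbation, $p$ is supported on a finite set $S$, fixes $\delta_{\gamma_0}$, and these commutators have norm less than $\epsilon/2$.

Apply Lemma \ref{copies} to $S$, the tensors $\mathrm{id}\otimes a$ and $\mathrm{id}^2\otimes a^*a$, a scale $L$ supporting $\F$, a small $\eta$, and $M=1$. Put $p_t=V_tpV_t^*$. For $T=b_n^{1/2}ab_n^{1/2}$ we have
$$
\|(1-p_t)Tp_t\|^2=\|p_tT^*Tp_t-p_tT^*p_tTp_t\|,
$$
and the right side is close to the corresponding quantity for $p$ and $\rho$. Hence $\|[p_t,T]\|\leq\epsilon$ for $\omega$-almost all $n$. The triples $(L\iota_t(S)\cap\Omega_n,\,p_t,\,\iota_t(\gamma_0))$ are then $k_n$ disjoint atoms, of size bounded independently of $n$. This contradicts the choice of counterexamples.
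\end{proof}

\section{Partitions of unity}\label{pousec}

In this section we colour the uncut part with $N+1$ colours, prescribing the values of colour zero on sets that dominate the cut. We use Haxell's theorem \cite{Hax}: if the vertices of a finite graph of degree at most $\Delta$ are partitioned into sets of size at least $2\Delta$, then there is an independent set meeting every part.

\begin{proposition}\label{pou}
Fix a finite set $\F\subseteq C_c(G)$, $\epsilon>0$, $l\in\N$, a finite set $\mathcal T\subseteq[0,1]$, and finitely many pairs $P_\alpha\subseteq O_\alpha$ with $P_\alpha$ compact and $O_\alpha$ open. There are a continuous $\mu:X\to[0,1]$ and positive $c_0,\dots,c_N\in A$ with sum one such that, writing $b=\min\{1,2-2\mu\}$ and $y_a=b^{1/2}ab^{1/2}$, the following hold.
\begin{enumerate}
\item[(i)] $\|[\mu,a]\|\leq\epsilon$ and $\|[c_i,y_a]\|\leq\epsilon$ for $a\in\F$.
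\item[(ii)] There are finite dimensional algebras $F_i$ and c.p.c.\ maps $\phi_i:A\to F_i$ and $\psi_i:F_i\to A$, with $\psi_i$ of order zero, such that $\|\psi_i\phi_i(a)-c_iy_a\|\leq\epsilon$ for $a\in\F$.
\item[(iii)] For each $\alpha$ and each $\tau\in\mathcal T$ there is an open set $R\subseteq O_\alpha\cap\{b=1\}$ with $l[P_\alpha\cap\{\mu>0\}]\leq[R]$ and $c_0f=\tau f$ for all $f\in C_0(R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to get errors that are a multiple of $\epsilon$ depending only on $N$. Take $\kappa_0,K,\delta$ from Proposition \ref{split}. Enlarge $K$ and shrink $\delta$ so that $K$ supports $\F$ and $(K,\delta)$-invariant functions commute with $\F$ up to $\epsilon$. With $n_0$ the number of pairs, put
$$
D=3^{2N+1},\qquad\Delta=\kappa_0Dn_0,\qquad\kappa=2\Delta m|\mathcal T|\kappa_0 .
$$
Apply Proposition \ref{cut} to $K,\delta/2,l,\kappa$ to get $\mu$, $H$, and $Y_\alpha$. Form $H_0$, $Z$, and $E$ as in Section \ref{towsec}. Then $y_a\in E$ whenever $a$ is supported in $K$.

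\medskip\noindent\emph{Step 1: a cover of bounded degree.}
About each point of $Z$ choose a chart as in Lemma \ref{charts} for $\epsilon$ and the elements $y_a$, $a\in\F$. Take it so small that $V_x$ misses $Y_\alpha$ if $x\notin\overline{Y_\alpha}$, and $V_x\subseteq O_\alpha\cap\{b=1\}$ if $x\in O_\alpha\cap\{\mu=0\}$.

Embed $Z$ in $\R^{2N+1}$, and intersect it with the open cubes obtained by doubling the cubes of a fine grid. This refines our cover to finitely many charts $U_\beta$, with centres $z_\beta$, each of which meets at most $D$ of them, itself included. Choose $g_\beta\in C_c(U_\beta)$ with values in $[0,1]$ such that the interiors $U'_\beta$ of the sets $\{g_\beta=1\}$ cover $Z$. By the choice of $\delta_0$ in Lemma \ref{charts}, a level meets at most one level of any given chart.

\medskip\noindent\emph{Step 2: disjoint atoms.}
A \emph{request} is a tuple $t=(\beta,\alpha,x,\tau,j)$ with $x\in z_\beta\cap\overline{Y_\alpha}$, $\tau\in\mathcal T$, and $1\leq j\leq m$. Fix $\beta$, $\alpha$, and an $H_0$-orbit $\Omega\subseteq z_\beta$. By Proposition \ref{cut}(i), the function $b1_\Omega$ is $(K,\delta)$-invariant. Apply Proposition \ref{split} to it, with $Q=\Omega\cap O_\alpha\cap\{\mu=0\}$. By Proposition \ref{cut}(iii), we get enough disjoint atoms to give $2\Delta$ of its own to each request with these $\beta,\alpha$ and with $x\in\Omega$.

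The \emph{tube} of an atom $(S,p,x)$ is the union of the levels over $U_\beta$ indexed by $S$. Each level lies in at most $n_0$ tubes of its own chart. So each tube meets at most $\Delta$ tubes. By Haxell's theorem we can select one atom $(S_t,p_t,x_t)$ for each request $t$ so that the selected tubes are disjoint.

For a request $t$ with chart $\beta$, write $g_t=g_\beta$ and $\tilde p_t=\pi_{z_\beta}(p_t)$. The projections $\tilde p_t$ are mutually orthogonal wherever they are defined. In any fibre of $E$, for scalars $|\lambda_t|\leq1$ and $a\in\F$,
\begin{equation}\label{comm}
\Big\|\Big[\sum\nolimits_t\lambda_t\tilde p_t\,,\,y_a\Big]\Big\|\leq3D\epsilon .
\end{equation}
Indeed, at most $D$ charts contribute. The contribution of one chart is within $2\epsilon$ of the corresponding commutator at its centre. That has norm at most $\epsilon$, because the sets $S_t$ are disjoint.

\medskip\noindent\emph{Step 3: a larger base space.}
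Let $(\mathbf e_t)$ be the standard basis of the Euclidean space indexed by the requests, and put
$$
Z'=(Z\times\{0\})\cup\bigcup\nolimits_t\{(z,g_t(z)\mathbf e_t):z\in Z\}.
$$
This is a finite union of copies of $Z$, so $\dim Z'\leq N$. We let $C(Z')$ act through the unital $*$-homomorphism
$$
C(Z')\to E,\qquad c\mapsto c(\cdot,0)+\sum\nolimits_t\big(c(\cdot,g_t\mathbf e_t)-c(\cdot,0)\big)\tilde p_t .
$$
By \eqref{comm}, contractions in $C(Z')$ commute with each $y_a$, $a\in\F$, up to $6D\epsilon$.

Call an open set $U\subseteq Z'$ \emph{good} if there is a c.p.c.\ map $\phi$ from $E$ to a finite dimensional algebra $F$ with the following property. For each $c\in C_0(U)$ with $0\leq c\leq1$, there is a c.p.c.\ order zero map $\psi:F\to\overline{cEc}$ such that
$$
\|\psi\phi(y_a)-c^{1/2}y_ac^{1/2}\|\leq7D\epsilon\qquad(a\in\F).
$$
The sheet $\{(z,g_t(z)\mathbf e_t):g_t(z)>0\}$ is good: take $F=p_tE_{z_\beta}p_t$, $\phi(y)=p_ty_{z_\beta}p_t$, and $\psi=c\,\pi_{z_\beta}$.

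Moreover, good sets cover $Z'$. To see this, fix $z\in Z$. The projections $\tilde p_t$ defined at $z$, together with the complement of their sum, form a partition of the identity near $z$. Let $F$ be the corresponding block diagonal subalgebra of $E_z$, and let $\phi$ be evaluation at $z$ followed by compression to the blocks. By semiprojectivity, $F$ lifts near $z$ to a $*$-homomorphism $\pi$ into the same blocks, so $\pi$ commutes with $C(Z')$. Compression to the blocks is an average of conjugations by symmetries, so by \eqref{comm} it moves $y_a$ by at most $6D\epsilon$. Thus $\pi\phi(y_a)$ is within $7D\epsilon$ of $y_a$ near $z$. The preimage in $Z'$ of a small neighbourhood of $z$ is therefore good, with $\psi=c\pi$.

\medskip\noindent\emph{Step 4: the colours.}
The closed sets $Z_t=\{(z,\mathbf e_t):g_t(z)=1\}$ are disjoint, and each lies in a good set. Choose a finite partition of unity $(\xi_u)$ on $Z'$, subordinate to good sets, such that for each request $t$ with value $\tau$, two of its members equal $(1+\tau)/2$ and $(1-\tau)/2$ on $Z_t$.

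Regard this partition as a map to a simplex. As $\dim Z'\leq N$, we can push the map into the $N$-skeleton, one face at a time, keeping each point in its carrier and changing nothing that already lies in the $N$-skeleton. Since $N\geq1$, the values on $Z_t$ are unchanged. For a non-empty set $\sigma$ of indices, put
$$
c_\sigma=|\sigma|\Big(\min_{u\in\sigma}\xi_u-\max_{u\notin\sigma}\xi_u\Big)_+,\qquad c_i=\sum_{|\sigma|=i+1}c_\sigma ,
$$
where an empty maximum is zero. Then $c_0+\dots+c_N=1$, and $c_0=\tau$ on $Z_t$. The terms in each $c_i$ are orthogonal, and each vanishes outside a good set. Part (i) follows from Step 3.

For (ii), the direct sum of the maps for the $c_\sigma$ with $|\sigma|=i+1$ approximates $\sum_\sigma c_\sigma^{1/2}y_ac_\sigma^{1/2}$ within $7D\epsilon$. This sum is the average of $cy_ac$ over the functions $c=\sum_\sigma\pm c_\sigma^{1/2}$. As $c^2=c_i$, it is within $6D\epsilon$ of $c_iy_a$. The map $a\mapsto\bigoplus_\sigma\phi_\sigma(y_a)$ is c.p.c.\ on the operator system of elements supported in $K$, and extends to $A$ by Arveson's theorem.

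For (iii), let $R$ be the union of the disjoint sets $V_{x_t}\cap q^{-1}(U'_\beta)$, over all requests $t$ with the given $\alpha$ and $\tau$. Then $R\subseteq O_\alpha\cap\{b=1\}$ by Step 1. Since $p_t$ fixes $\delta_{x_t}$ and $g_t=1$ on $U'_\beta$, we have $c_0f=\tau f$ for $f\in C_0(R)$. For each $j$, the sets $V_x\cap q^{-1}(U'_\beta)$ belonging to requests $(\beta,\alpha,x,\tau,j)$ cover $Y_\alpha$, and each has the same class as the corresponding piece of $R$. Hence $m[Y_\alpha]\leq[R]$, and Proposition \ref{cut}(ii) completes the proof.
\end{proof}

\section{Nuclear dimension}\label{ndsec}

In this section we absorb the cut into colour zero and prove the results of the introduction. We work in $\D=A_\omega\cap A'$, and identify a matrix $x$ with $x\oplus0$. We write $x\sim_\epsilon x'$ if $x'$ is within $\epsilon$ of a unitary conjugate of $x$ in some $M_k(\D)$.

\begin{definition}
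A positive contraction $h\in M_k(\D)$ is \emph{flat} if there are $k'\geq k$, finite dimensional algebras $F_n$, and c.p.c.\ maps $\phi_n:A\to F_n$ and $\psi_n:F_n\to M_{k'}(A)$, with $\psi_n$ of order zero, such that $(\psi_n\phi_n(a))_n=ha$ for all $a\in A$.
\end{definition}

Flatness is preserved by direct sums and by scalars in $[0,1]$. As unitaries lift from ultrapowers, it is also preserved by unitary conjugation.

\subsection*{Absorption}

Fix $M\in\N$, and put $J_k=((k-1)/M,k/M)$ for $1\leq k\leq M$. For a positive contraction $y$, let $y_{J_k}=f(y)$, where $f\geq0$ is continuous and non-zero exactly on $J_k$.

\begin{lemma}\label{absorb}
Let $x,x',y$ be positive contractions in matrix algebras over $\D$. Suppose that $x$ and $x'$ commute, and that $|x-x'|\precsim y_{J_k}$ over $\D$ for all $k$. Then $x\oplus y\sim_{5/M}x'\oplus y$.
\end{lemma}

\begin{proof}
Put $\Lambda(t)=\operatorname{diag}(t,1/M,2/M,\dots,1)$. There is a continuous unitary path $U:[0,1]\to M_{M+1}$ with
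$$
\|U(t)\Lambda(t)U(t)^*-\Lambda(0)\|\leq1/M .
$$
Indeed, start with $U(0)=1$. As $t$ crosses $J_k$, rotate the $k$th and $(k+1)$st coordinates so as to interchange the entries $t$ and $k/M$.

Fix a small $\eta>0$. Let $z=(|x-x'|-\eta)_+$, and let $\mathcal C$ be the ideal generated by $z$ in $C^*(1,x,x')$. Choose a positive contraction $x''\in x+\mathcal C$ within $2\eta$ of $x'$. By hypothesis there are $v_k$ with $v_k^*v_k=z$ and $v_kv_k^*$ in the hereditary subalgebra of $f_k(y)$, for some $f_k\in C_c(J_k)$. By functional calculus, choose $y'$ within $1/M$ of $y$ such that $y'v_k=(k/M)v_k$.

The $v_k$ have orthogonal ranges. Their polar decompositions therefore give a $*$-homomorphism $\Phi$ on $M_{M+1}(\mathcal C)$ whose first diagonal corner is $c\mapsto c\oplus0$, and such that $x\oplus y'$ multiplies its image as $\Lambda(x)$ does. The unitary $u=U(x'')^*U(x)$ lies in $1+M_{M+1}(\mathcal C)$. Extending $\Phi$ unitally, we get
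$$
\Phi(u)(x\oplus y')\Phi(u)^*-(x''\oplus y')=\Phi\big(u\Lambda(x)u^*-\Lambda(x'')\big),
$$
which has norm at most $2/M$. The total error is at most $4/M+2\eta$.
\end{proof}

The next lemma turns comparison in $A_\omega$ into comparison in $\D$.

\begin{lemma}\label{transfer}
Let $h,w\in\D$ be positive contractions, let $l\in\N$, and let $\tau_1,\dots,\tau_m$ be distinct points of $J_k$. Suppose that for each $\nu$, each open $O\subseteq X$, and each positive $f\in C_c(O)$, there is a row $v$ of length $l$ with
$$
v^*v=wf\otimes1_l,\qquad hv=\tau_\nu v,
$$
whose entries are represented by sequences in $\overline{C_0(O)A}$. Then $w\otimes1_l\precsim h_{J_k}$ over $\D$.
\end{lemma}

\begin{proof}
Fix a finite set $\F\subseteq C_c(G)$ containing $1$, and use Construction \ref{system} for a scale supporting $\F$. Dividing by the relevant sums, we may instead assume that $\sum_if_i=1$ and that $\sum_\beta g_\beta=1$ on each $Z^i$. The errors below can be made arbitrarily small by the choice of $\delta$ and of the charts.

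In each tower $T$ of the family $\nu$, lying over $U_\beta$, choose a level $V_{x_T}$. Apply the hypothesis to $\tau_\nu$, to $f=g_\beta1_{V_{x_T}}$, and to an open set $O$ with $\supp f\subseteq O\subseteq\overline O\subseteq V_{x_T}$. Call the result $v_T$, and put
$$
u_\nu=\sum_{T\in\nu}\ \sum_xe_{xx_T}\,v_T\,e_{x_Tx},
$$
where $x$ indexes the levels of $T$. The matrix units here can be cut down to elements of $A$ without changing the sum, so they commute with $h$ and $w$. Hence $hu_\nu=\tau_\nu u_\nu$ and $u_\nu^*e_{xx'}u_\nu=wg_\beta e_{xx'}\otimes1_l$. By Lemma \ref{charts}(iii),
$$
u_\nu^*f_i^{1/2}af_i^{1/2}u_\nu\approx wg_\nu f_i^{1/2}af_i^{1/2}\otimes1_l\qquad(a\in\F).
$$
Put $v=\sum_\nu f_i^{1/2}u_\nu$, with $i$ the index belonging to $\nu$. As the $\tau_\nu$ are distinct and $h$ commutes with $A$, the cross terms in $v^*av$ vanish. So $v^*av\approx wa\otimes1_l$. Also $g(h)v=v$ for any fixed $g\in C_0(J_k)$ that is one at all the $\tau_\nu$.

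A diagonal argument gives $v$ with $g(h)v=v$ and $v^*av=wa\otimes1_l$ for all $a\in A$. Expanding shows that $(av-va)^*(av-va)=0$. So $v$ has entries in $\D$, and $w\otimes1_l=v^*g(h)v\precsim h_{J_k}$.
\end{proof}

\subsection*{Completion of the proof of Theorem \ref{main}}

\begin{proof}[Proof under the standing assumptions]
Put $l=mM$, and let $\mathcal T$ consist of $m$ points from each $J_k$. Choose increasing finite sets $\F_n\subseteq C_c(G)$ with dense union. Choose a countable list of pairs $P_\alpha\subseteq O_\alpha$ such that one of them lies between any given compact set and any open neighbourhood of it. Apply Proposition \ref{pou} to $\F_n$, $1/n$, and the first $n$ pairs. In the ultrapower this gives $\mu\in\D\cap C(X)_\omega$ and $c_i\in A_\omega$. Put
$$
b=\min\{1,2-2\mu\},\qquad w=\min\{1,2\mu\},\qquad h_i=c_ib,\qquad h=h_0+(1-b).
$$
By part (i) of that proposition, $c_i$ commutes with $bA$, so $h_i\in\D$ and $h$ commutes with $h_0$. By part (ii), each $h_i$ is flat. Moreover,
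$$
h+h_1+\dots+h_N=1,\qquad w(1-b)=1-b .
$$

Let $f\in C_c(O)$ be positive and let $\tau\in\mathcal T$. For big $n$, part (iii) gives a set $R_n\subseteq O$ and a row $v_n$ with entries in $\overline{C_0(R_n)A}$ such that $v_n^*v_n=(w_nf-1/n)_+\otimes1_l$. On these entries $b_n$ acts as $1$ and $c_{0,n}$ acts as $\tau$. So $v=(v_n)$ satisfies $hv=\tau v$, and Lemma \ref{transfer} gives
\begin{equation}\label{room}
w\otimes1_l\precsim h_{J_k}\qquad(1\leq k\leq M).
\end{equation}

Next apply Construction \ref{system} at stage $n$ to $\F_n\cup w_n^{1/2}\F_nw_n^{1/2}$, with accuracy $1/n$. We obtain $\chi_1,\dots,\chi_m\in\D\cap C(X)_\omega$ with $\max_\nu\chi_\nu=1$. By \eqref{factor}, each $w\chi_\nu$ is flat. Choose $t_k\in J_k$, and consider the flat element
$$
y=\bigoplus_{k=1}^M\bigoplus_{\nu=1}^mt_kw\chi_\nu\in M_l(\D).
$$
As $y\precsim w\otimes1_l$, line \eqref{room} and Lemma \ref{absorb} give $h\sim_{5/M}h\oplus y$.

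Now work in the commutative algebra generated by $1$, $\mu$, and the $\chi_\nu$. Wherever $1-b$ is non-zero we have $w=1$, so some $t_kw\chi_\nu$ equals $t_k$. Hence $h-h_0=1-b\precsim y_{J_k}$ for all $k$. A second application of Lemma \ref{absorb} gives $h\oplus y\sim_{5/M}h_0\oplus y$, and $h_0\oplus y$ is flat.

So $1$ is within $10/M$ of a sum of $N+1$ flat elements. As $M$ is arbitrary, the corner embedding $A\to A\otimes\mathcal K$ is a pointwise limit of sums of $N+1$ maps $\psi\phi$ of the kind in the definition of nuclear dimension. Tensoring with $M_j$ and identifying $M_j\otimes\mathcal K$ with $\mathcal K$ gives the same for each standard inclusion $M_j(A)\to A\otimes\mathcal K$. Thus $\dn(A\otimes\mathcal K)\leq N$, and $\dn A\leq N$ by \cite[Corollary 2.8]{WZ}.
\end{proof}

\begin{proof}[Proof in general]
We may assume $N\geq1$. If $X$ is not compact, adjoin a unit at infinity to $G$ and extend the twist trivially, as in \cite{CDGHV}. The new unit space still has dimension at most $N$. The dynamic asymptotic dimension remains finite: the non-unit arrows in a compact set form a compact subset of $G$, and one more open set covers the units that they do not touch. Nuclear dimension passes to ideals, so we may assume that $X$ is compact.

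It remains to remove second countability. Call $v\in C_c(G)$ a \emph{free normalizer} if it is supported in an open bisection with disjoint source and range. As $G$ is free, every element of $C_c(G)$ is a sum of a function on $X$ and finitely many free normalizers. Let $\F\subseteq C_c(G)$ be finite. By enlarging them alternately countably many times, we find a separable unital subalgebra $D_0\subseteq C(X)$ and a countable self-adjoint set $\mathcal N$ of free normalizers with the following properties.
\begin{enumerate}
\item[(a)] We have $vD_0v^*\subseteq D_0$ for $v\in\mathcal N$, and the closed span $A_0$ of $D_0\cup\mathcal N$ is a $C^*$-algebra containing $\F$.
\item[(b)] The spectrum $X_0$ of $D_0$ has dimension at most $N$.
\item[(c)] For each finite $\mathcal N'\subseteq\mathcal N$, the algebra $D_0$ contains functions $f_0,\dots,f_d$ as in Lemma \ref{basic}(i) for a scale supporting $\mathcal N'$.
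\end{enumerate}
For (b) we use Marde\v si\'c's factorization theorem at each stage, and the fact that inverse limits do not raise dimension. For (c), note that Lemma \ref{basic}(i) does not use countability.

The canonical expectation restricts to a faithful expectation $A_0\to D_0$ whose kernel is spanned by $\mathcal N$. By Kumjian's theorem \cite{Kum}, $A_0\cong C^*_r(G_0,\Sigma_0)$ for a free second countable groupoid $G_0$ with unit space $X_0$. The bisections determined by $\mathcal N$ cover $G_0\setminus X_0$, and paths along them lift through the surjection $X\to X_0$. So (c) shows that $G_0$ has dynamic asymptotic dimension at most $d$. Hence $\dn A_0\leq N$. As $\F$ was arbitrary, Arveson's theorem gives $\dn A\leq N$.
\end{proof}

\subsection*{Consequences}

\begin{proof}[Proof of Theorem \ref{imp}]
For (i), take the disjoint union of the space $[0,1]^N$ and the coarse groupoid of $\Z^d$. It has dynamic asymptotic dimension $d$ by \cite[Theorem 6.4]{GWY}. Its algebra is $C([0,1]^N)\oplus C^*_u(\Z^d)$. The first summand has nuclear dimension $N$, and the second has non-zero nuclear dimension by \cite[Corollary 1.5]{LW}.

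For (ii), recall that a separable algebra has nuclear dimension zero exactly when it is AF. This gives the first statement. For the second, let $V\subseteq X$ be open, and put $V_1=\{x\in V:Gx\cap V=\{x\}\}$. This set is closed in $V$, and $C_0(V_1)$ is a quotient of the hereditary subalgebra $C^*_r(G|_V,\Sigma)$. So $\dim V_1\leq\dn C^*_r(G,\Sigma)$ by \cite[Section 2]{WZ}. As $V$ runs over a countable base, the $\sigma$-compact sets $V_1$ exhaust the units with discrete orbit. The countable sum theorem gives the required lower bound.

For (iii), we may assume $\dim X<\infty$. The action then has finite dynamic asymptotic dimension by \cite[Corollary C]{BoLi}, and Theorem \ref{main} applies.
\end{proof}

\begin{corollary}
For $n\geq1$, the crossed product of any free action of $\Z^n$ on the Cantor set or on the circle has nuclear dimension exactly one.
\end{corollary}

\begin{proof}
The upper bound is Theorem \ref{imp}(iii). The canonical unitary of a generator of $\Z^n$ has non-zero class in $K_1$, so the algebra is not AF.
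\end{proof}

This includes the free Denjoy actions of $\Z^n$ studied in \cite{Bell}.

\begin{remark}
Theorem \ref{main} is optimal as a bound in terms of $N$ and $d\geq1$, but it does not compute the nuclear dimension of every individual algebra. In the second countable case, let $N_0$ be the dimension of the set of units with discrete orbit. We have proved that $N_0\leq\dn C^*_r(G,\Sigma)\leq\max\{N,1\}$. We expect that the upper bound can be replaced by $\max\{N_0,1\}$, but have not proved this. We also make no claim about groupoids with isotropy, as freeness is used in Lemma \ref{marker} and throughout Section \ref{splitsec}.
\end{remark}

\end{document}
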